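\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bW}{\mathbf W}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mI}{\mathcal I}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mK}{\mathcal K}
\newcommand{\mN}{\mathcal N}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mU}{\mathcal U}
\newcommand{\mV}{\mathcal V}
\newcommand{\mW}{\mathcal W}
\newcommand{\mY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[The fair-competition regime in any dimension]{Long-time behaviour of diffusing and self-attracting particles in the fair-competition regime in any dimension}
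\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the long-time behaviour of the aggregation-diffusion equation with porous medium diffusion and attractive kernel $|x|^k/k$ in the fair-competition regime. The results hold in every dimension $N$, for every $-N<k<0$, and for all bounded initial data with finite second moment, with no symmetry, smallness or stability condition. For sub-critical interaction strength, every solution converges to a unique self-similar profile at the optimal rate. For super-critical interaction strength, every solution blows up in finite time. For critical interaction strength, a solution converges to a stationary state if and only if its initial moment of order $2-k$ is finite. Otherwise it spreads along the family of stationary states, at a speed which we compute. We also prove uniqueness of stationary states in the whole range of $k$.
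\end{abstract}

\maketitle

\section{Introduction}

Particles which repel each other at short range and attract each other at long range, such as chemotactic cells or a self-gravitating gas, are commonly described by the equation
\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho^m+2\chi\dv(\rho\nabla S),\qquad S=W*\rho,\qquad W(x)=\frac{|x|^k}{k},
\end{equation}
for a probability density $\rho(t,\cdot)$ on $\RR^N$. Here $\chi>0$ is the interaction strength, and we consider singular kernels, $-N<k<0$. Equation \eqref{eq:KS} is the gradient flow, for the quadratic Wasserstein distance $\bW$, of the free energy
\[
\mF[\rho]=\mU[\rho]+\chi\mW[\rho]=\int U(\rho)\,dx+\chi\iint W(x-y)\rho(x)\rho(y)\,dxdy,\qquad U(\rho)=\frac{\rho^m}{m-1}.
\]
We work throughout in the \emph{fair-competition regime} $m=1-k/N\in(1,2)$, where the two terms have the same homogeneity under dilations. Let $C_*$ be the best constant in the following variant of the Hardy--Littlewood--Sobolev (HLS) inequality:
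\begin{equation}\label{eq:HLS}
\iint|x-y|^k|f(x)||f(y)|\,dxdy\le C_*\|f\|_1^{2-m}\|f\|_m^m .
\end{equation}
It is finite and attained \cite{BCL,CCH1}. The critical interaction strength is $\chi_c=N/C_*$, so that $\mF\ge(1-\chi/\chi_c)\,\mU$ on probability densities.

Calvez, Carrillo and Hoffmann \cite{CCH2} studied the case $N=1$. They proved that stationary states and self-similar profiles are unique, and left one problem open in each of the three cases. For $\chi<\chi_c$ they obtained convergence to self-similarity at rate $e^{-t}$ in rescaled variables, but only if the optimal map from the profile to the solution has Lipschitz constant at most $1+1/m$ at all times. For $\chi=\chi_c$ their result needs the same condition together with a bound on the second moment, and they conjectured that this bound always holds. For $\chi>\chi_c$ they asked whether solutions with positive energy must blow up, as Calvez and Gallou\"et \cite{CG} had shown for a particle approximation outside a finite set of values of $\chi$.

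In higher dimensions, most is known for the Newtonian kernel $k=2-N$, starting with the work of Blanchet, Carrillo and Lauren\c cot \cite{BCL}. There a comparison principle is available for radial solutions. Bedrossian and Kim \cite{BK} used it to show that radial super-critical solutions blow up. Yao \cite{Yao} proved convergence of radial, compactly supported solutions for $\chi\le\chi_c$, and of non-radial, compactly supported solutions for small $\chi$. Blow-up of all super-critical solutions is recorded as an open problem in \cite{EFS}; see also \cite{LM} for recent smoothing and decay estimates. Related results in other regimes include exponential convergence in one dimension for smooth kernels and $m>2$ \cite{Deng}, and the critical dynamics for $N=2$, $k=0$ \cite{BC}. As for stationary states, they are radially decreasing \cite{CHVY,CHMV}, and they are known to be unique when $k\le2-N$ \cite{CCH2,CCH3,CGHMV}. The general uniqueness theorem of \cite{DYY} requires $m\ge2$.

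In this paper we answer the three questions of \cite{CCH2}, for all $N\ge1$ and all $-N<k<0$, without symmetry assumptions (Theorem \ref{thm:main}). The stability condition can be removed, and all super-critical solutions blow up. The conjecture on the second moment holds exactly when $\int|x|^{2-k}\rho_0<\infty$. The reason is that a critical solution consists of an almost stationary core and a tail which falls onto it. The core expands at a speed proportional to the mass it is still missing, and a particle starting at $x$ needs a time of order $|x|^{2-k}$ to arrive. We also remove the restriction $k\le 2-N$ from the uniqueness theorem (Theorem \ref{thm:unique}).

The proofs build on several existing ideas. The monotonicity of the energy at fixed second moment comes from \cite{CG,CCH2}. Radial densities are parametrised by horizontal layers as in Delgadino, Yan and Yao \cite{DYY}; our observation is that, although $m<2$, the energy is convex in the $k$-th power of the radius of the layers. Densities with small dissipation are analysed with an infinitesimal form of continuous Steiner symmetrisation \cite{Brock}, a tool brought to these equations in \cite{CHVY} and used quantitatively in \cite{Shu}. The linearised operator is treated by Perron--Frobenius arguments, which are standard for non-radial perturbations (see for instance \cite{FLS}) and which turn out to apply here to radial ones too.

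Section \ref{sec:prelim} contains the definitions, the main statements and a local smoothing estimate. In Section \ref{sec:ineq} we prove the functional inequalities and the uniqueness theorem. Section \ref{sec:LTA} treats the long-time asymptotics in the critical, sub-critical and super-critical cases.

\section{Preliminaries}\label{sec:prelim}

\subsection{Solutions and Stationary States: Definition \& Basic Properties}

We set
\[
q=2-k>2,\qquad s=N+k>0,\qquad p=\frac1{m-1}=\frac N{|k|}>1,
\]
and write $u=U'(\rho)$ for the pressure. If $\Gamma_\tau$ is the heat kernel, then
\begin{equation}\label{eq:heat}
W=-\int_0^\infty\Gamma_\tau\,d\nu(\tau),\qquad d\nu=c_{N,k}\,\tau^{s/2-1}d\tau,\quad c_{N,k}>0 .
\end{equation}
Let $\mY$ be the set of bounded probability densities with $\mV[\rho]=\int|x|^2\rho<\infty$. We call $\rho\in\mY$ \emph{regular} if $\sqrt\rho\,\nabla u:=\frac{2m}{2m-1}\nabla\rho^{m-1/2}$ belongs to $L^2$. In that case $\nabla\rho^{3/2}=\frac3{2m}\rho^{2-m}\sqrt\rho\,\nabla u\in L^2$.

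To define the force, put
\[
Z_\delta(z)=\nabla W(z)1_{|z|\ge\delta},\qquad \mN_\delta g(x)=\int_{|z|<\delta}|z|^{k-1}|g(x+z)-g(x)|\,dz .
\]
Minkowski's inequality gives, for $0<r\le\infty$,
\begin{equation}\label{eq:near}
\|\mN_\delta g\|_{L^2(B_r)}\le C\delta^s\|\nabla g\|_{L^2(B_{r+\delta})}.
\end{equation}
Since $\nabla W$ is odd and $\sqrt a\,|a-b|\le|a^{3/2}-b^{3/2}|$, the principal value $\nabla S=\lim_{\delta\to0}Z_\delta*\rho$ exists in $L^2(\rho\,dx)$ for regular $\rho$, and
\begin{equation}\label{eq:force}
\sqrt\rho\,|\nabla S-Z_\delta*\rho|\le\sqrt\rho\,\mN_\delta\rho\le\mN_\delta(\rho^{3/2}),\qquad |Z_\delta*\rho|\le\delta^{k-1}.
\end{equation}
For $\mu\ge0$ we define the confined energy, its gradient and its dissipation:
\[
\mF_\mu=\mF+\frac\mu2\mV,\qquad \xi_\mu[\rho]=\nabla u+2\chi\nabla S+\mu x,\qquad \mI_\mu[\rho]=\int\rho\,|\xi_\mu|^2 .
\]
For every Lipschitz vector field $\varphi$,
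\begin{equation}\label{eq:weak}
\int\rho\,\xi_\mu\cdot\varphi=-\int\rho^m\dv\varphi+\chi\iint\nabla W(x-y)\cdot(\varphi(x)-\varphi(y))\rho(x)\rho(y)+\mu\int\rho\,x\cdot\varphi .
\end{equation}
We shall often use that the integrand of the double integral is non-negative when $\varphi$ is the gradient of a convex function.

\begin{definition}\label{def:sol}
A \textbf{solution} of \eqref{eq:KS} on $[0,T)$ is a narrowly continuous curve in $\mY$ such that $\|\rho(t)\|_\infty$ and $\mV[\rho(t)]$ are locally bounded on $[0,T)$, $\nabla\rho^{m-1/2}\in L^2_{loc}([0,T);L^2)$, and $\partial_t\rho=\dv(\rho\,\xi_0)$ in the sense of distributions. A \textbf{stationary state} of $\mF_\mu$ is a regular density with $\mI_\mu=0$.
\end{definition}

This is the regularity of the free energy solutions of \cite{BCL}. A solution satisfies
\begin{equation}\label{eq:energy}
\frac d{dt}\mF[\rho]=-\mI_0[\rho],\qquad \frac d{dt}\mV[\rho]=2|k|\mF[\rho],\qquad \bW(\rho(t),\rho(t'))^2\le(t'-t)\int_t^{t'}\mI_0[\rho]
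\end{equation}
for $t<t'$, and its centre of mass is constant. Indeed, the last inequality is \cite[Theorem 8.3.1]{AGS}, and the moments are computed from \eqref{eq:weak}. The first identity is the chain rule. It holds for the displacement convex functional $\mU$ by \cite[Sections 10.1.2 and 10.4.3]{AGS}. For $\mW$, one truncates the kernel at $|x|=\delta$ and lets $\delta\to0$ using \eqref{eq:near} and \eqref{eq:force}.

The equation is invariant under $\rho\mapsto\ell^N\rho(\ell^qt,\ell x)$. In \emph{rescaled variables}, the density
\[
\tilde\rho(t,x)=e^{Nt}\rho\big((e^{qt}-1)/q,\,e^tx\big)
\]
solves $\partial_t\tilde\rho=\dv(\tilde\rho\,\xi_1)$, and the first and last relations in \eqref{eq:energy} hold with $\mF_1$ and $\mI_1$. Stationary states of $\mF_1$ are the self-similar profiles of \eqref{eq:KS}.

\begin{definition}
A \textbf{$\mu$-profile} is a bounded, radially non-increasing probability density $\bar\rho$ whose pressure satisfies, for some constant $\gamma$,
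\begin{equation}\label{eq:profile}
\bar u=(-\psi)_+,\qquad \psi=2\chi\bar S+\frac\mu2|x|^2+\gamma,\qquad \bar S=W*\bar\rho .
\end{equation}
\end{definition}

A profile has compact support. This is clear if $\mu>0$. If $\mu=0$ then $\gamma>0$, since otherwise $\bar\rho\ge c|x|^{-N}$ at infinity. We write $B=B_{\bar R}=\{\bar\rho>0\}$. Convolution with $W$ gains any number less than $s$ of H\"older derivatives, and $p>1$, so a bootstrap in \eqref{eq:profile} gives $\bar S,\bar\rho\in C^1(\RR^N)$. Let $y^*$ be the reflection of $y$ in $\{y_1=0\}$. Then
\[
\partial_1\bar S(x)=\int_{y_1>0}\big(W(x-y)-W(x-y^*)\big)\partial_1\bar\rho(y)\,dy>0\qquad\text{for }x_1>0 .
\]
Hence the radial derivatives satisfy $\psi'>0$ on $(0,\infty)$ and $\bar\rho'<0$ on $(0,\bar R)$. Every $\mu$-profile is a stationary state of $\mF_\mu$.

\subsection{Overview of Results}

\begin{theorem}[Uniqueness]\label{thm:unique}
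Let $N\ge1$ and $-N<k<0$. The functional $\mF$ has a stationary state if and only if $\chi=\chi_c$. It is unique up to translations and dilations, and it is the optimiser of \eqref{eq:HLS}. The functional $\mF_1$ has a stationary state if and only if $\chi<\chi_c$. It is unique, and it is the minimiser of $\mF_1$.
\end{theorem}

Every $\rho_0\in\mY$ is the initial datum of a solution on a maximal interval $[0,T_*)$, see Proposition \ref{prop:exist}. The main theorem applies to each such solution.

\begin{theorem}[Long-Time Asymptotics]\label{thm:main}
Let $N\ge1$, $-N<k<0$ and $m=1-k/N$. Let $\rho$ be a maximal solution of \eqref{eq:KS} whose initial datum $\rho_0\in\mY$ has zero centre of mass.
\begin{enumerate}
\item[(i)] Let $\chi=\chi_c$, let $\bar\rho$ be the centred stationary state with $\mV[\bar\rho]=1$, and let $\sigma(t)^2=\mV[\rho(t)]$. Then $T_*=\infty$, and $\hat\rho(t,x)=\sigma(t)^N\rho(t,\sigma(t)x)$ is uniformly bounded and converges to $\bar\rho$ in $\bW$ and in $L^1$. If $\int|x|^{2-k}\rho_0<\infty$, then $\sigma$ has a finite positive limit, so that $\rho(t)$ converges to a stationary state. Otherwise $\sigma(t)\to\infty$, and
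\begin{equation}\label{eq:law}
\sigma(t)^{2-k}\sim\frac{(N+k)\|\bar\rho\|_m^m}{2\chi_c}\int\min\big\{|x|^{2-k},\,2(2-k)\chi_c\,t\big\}\,\rho_0(x)\,dx\qquad\text{as }t\to\infty .
\end{equation}
\item[(ii)] Let $\chi<\chi_c$, and let $\bar\rho$ be the stationary state of $\mF_1$. Then $T_*=\infty$, the rescaled solution $\tilde\rho$ is uniformly bounded, and
\[
\mF_1[\tilde\rho(t)]-\mF_1[\bar\rho]\le Ce^{-2t},\qquad \bW(\tilde\rho(t),\bar\rho)\le Ce^{-t}.
\]
There are data for which $e^{-t}$ cannot be replaced by $e^{-at}$ for any $a>1$.
\item[(iii)] Let $\chi>\chi_c$. Then $T_*<\infty$, and $\|\rho(t)\|_\infty\to\infty$ as $t\to T_*$.
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
The constant $C$ in (ii) depends on the solution. It comes from a compactness argument and is not explicit. Part (i) disproves the conjecture of \cite[Section 4.1.1]{CCH2} for general data with finite second moment, and proves it under the weakest possible additional assumption. We neither use nor prove uniqueness for the Cauchy problem, and we do not consider $k\ge0$.
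\end{remark}

\subsection{Regularity Tools}

We use the standard absorption lemma \cite[Lemma 6.1]{Giusti}: if $X\ge0$ is bounded on an interval and $X(r)\le\frac12X(r')+A(r'-r)^{-b}$ for all $r<r'$, then $X(r)\le C_bA(r'-r)^{-b}$.

\begin{lemma}[Local Smoothing]\label{lem:smooth}
For every $\eta>0$ there is $\eps(\eta)>0$, depending also on $N,k,\chi$, with the following property. If $\rho$ is a solution on $[0,T)$, $r^q\le t_0<T$, and $\int_{B_r(x_0)}\rho(t)\le\eps(\eta)$ for $t_0-r^q\le t\le t_0$, then $\rho(t_0)\le\eta r^{-N}$ a.e.\ in $B_{r/2}(x_0)$.
\end{lemma}

\begin{proof}
We combine De Giorgi's iteration with a point-selection argument of the type used by Schoen for harmonic maps. We may assume $r=1$ and $(t_0,x_0)=(0,0)$. For $0\le\lambda\le1$ let $P_\lambda=(-1+\lambda/2,0]\times B_{1-\lambda/2}$.

\step{Step 1. For each $H>0$ there is $\eps_1(H)>0$ such that, if $\rho\le H$ in $P_0$ and $|\{\rho>2^{-N-3}H\}\cap P_0|\le\eps_1$, then $\rho\le2^{-N-2}H$ in $P_1$.}
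Let $v_\lambda=(\rho-2^{-N-3}(1+\lambda)H)_+$ and
\[
A(\lambda)=|\{v_\lambda>0\}\cap P_\lambda|,\qquad X(\lambda)=\|v_\lambda\|_{L^\infty_tL^2_x(P_\lambda)}^2+\|\nabla v_\lambda\|_{L^2(P_\lambda)}^2 .
\]
Take $\lambda'<\lambda$, $d=\lambda-\lambda'$ and $0<\delta\le d/4$. Test the equation with $\zeta^2v_\lambda$, where $\zeta$ is a cut-off between $P_\lambda$ and $P_{\lambda-d/2}$. The diffusion is uniformly parabolic on $\{v_\lambda>0\}$, so
\[
X(\lambda)\le Cd^{-2}A(\lambda')+C\iint_{P_{\lambda-d/2}\cap\{v_\lambda>0\}}|\nabla S|^2 .
\]
If $v_\lambda(x)>0$ and $y\in B_1$, then $|\rho(y)-\rho(x)|\le Cd^{-1}|v_{\lambda'}(y)-v_{\lambda'}(x)|$. Thus $|\nabla S|\le Cd^{-1}\mN_\delta v_{\lambda'}+\delta^{k-1}$ in the last integral, and \eqref{eq:near} yields
\[
X(\lambda)\le Cd^{-2}\delta^{2s}X(\lambda')+C\delta^{2k-2}A(\lambda').
\]
Choose $\delta=c\,d^{1+1/s}$ with $c$ small. The absorption lemma gives $X(\lambda)\le Cd^{-b}A(\lambda')$ for some $b>0$. The parabolic Sobolev inequality $\iint_{P_\lambda}v_\lambda^{2+4/N}\le CX(\lambda)^{1+2/N}$ and Chebyshev's inequality, used at the level $\lambda-d/2$, then give $A(\lambda)\le Cd^{-b'}A(\lambda')^{1+2/N}$. If $A(0)$ is small, it follows that $A(1-2^{-j})\to0$.

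\step{Step 2.} Let $d(t,x)=\min\{1-|x|,1-|t|^{1/q}\}$ and $\Lambda=\|d^N\rho\|_{L^\infty(P_0)}$. It suffices to show that $\Lambda\le H:=2^{-N}\eta$. If not, pick a Lebesgue point $(t_1,x_1)$ of $\rho$ at which $d^N\rho>\Lambda/2$, and let $\ell=\frac12d(t_1,x_1)(H/\Lambda)^{1/N}$. The solution $\ell^N\rho(t_1+\ell^qt,x_1+\ell x)$ is at most $H$ in $P_0$, has mass at most $\eps(\eta)$ in $B_1$ at each time in $(-1,0]$, and has Lebesgue value greater than $2^{-N-1}H$ at the origin. This contradicts Step 1 if $\eps(\eta)=2^{-N-3}H\eps_1(H)$.
\end{proof}

\begin{proposition}\label{prop:exist}
Every $\rho_0\in\mY$ is the initial datum of a solution on an interval whose length depends only on an upper bound for $\|\rho_0\|_\infty$. Hence every solution extends to a maximal one, and $\|\rho(t)\|_\infty\to\infty$ as $t\to T_*$ if $T_*<\infty$.
\end{proposition}

\begin{proof}
Replace $W$ by the Schwartz function $W_n=-\int_{1/n}^n\Gamma_\tau\,d\nu$. The energy is then displacement semi-convex, and has a global gradient flow $\rho_n$ \cite[Chapter 11]{AGS}. This solves a porous medium equation with a drift that is smooth in $x$, so $\|\rho_n(t')\|_\infty\le e^{C_n(t'-t)}\|\rho_n(t)\|_\infty$ for $t<t'$ by the maximum principle.

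Since $\nabla W_n$ is odd and $|\nabla W_n|\le|\nabla W|$, both \eqref{eq:force} and Step 1 above hold uniformly in $n$. Take $H\ge2^{N+3}\|\rho_0\|_\infty$. Then every $v_\lambda$ vanishes at $t=0$, so Step 1 also applies to unit cylinders cut off at the initial time. It shows that, for $t\le T_0=\min\{1/2,\eps_1(H)/|B_1|\}$, the bound $\rho_n\le H$ on $[0,t]$ improves to $\rho_n\le2^{-N-2}H$. Therefore $\rho_n\le H$ on $[0,T_0]$. On this interval, \eqref{eq:near} and \eqref{eq:force} with $\delta$ small give $\frac d{dt}\mU[\rho_n]\le-\frac14\int\rho_n|\nabla u_n|^2+C$. So $\nabla\rho_n^{m-1/2}$ is bounded in $L^2_{t,x}$, and the curves $\rho_n$ are uniformly H\"older continuous for $\bW$. A subsequence converges narrowly at each time and strongly in $L^1_{t,x}$, and we pass to the limit in the right-hand side of \eqref{eq:weak}.
\end{proof}

\section{Functional inequalities}\label{sec:ineq}

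\subsection{Profiles are Minimisers}

Let $\beta_r=1_{B_r}/|B_r|$. For a radial function $g$, define
\[
Dg(r)=\int g\,\beta_r-g(r),\qquad\text{so that}\qquad \frac d{dr}\int g\,\beta_r=-\frac NrDg(r).
\]
We regard $Dg$ as a radial function on $\RR^N$. Note that $D1=0$, $D|x|^2=-2r^2/(N+2)$ and $D\beta_t(r)=1_{r>t}/|B_r|$. The following positivity property is what allows us to treat every $k$.

\begin{lemma}\label{lem:kernel}
There is a symmetric kernel $\mK>0$ such that
\begin{equation}\label{eq:kernel}
D(W*g)(r)=-\int_{\RR^N}\mK(r,|y|)\,Dg(y)\,dy
\end{equation}
for $g=\beta_t$ and for all radial $g\in C_c(\RR^N)$. Moreover, for all $r,t,\bar r,\bar t>0$,
\begin{equation}\label{eq:tangent}
\int\beta_r\,W*\beta_t\ge p\,(r/\bar r)^kD(W*\beta_{\bar t})(\bar r)+p\,(t/\bar t)^kD(W*\beta_{\bar r})(\bar t),
\end{equation}
with equality if $(r,t)=(\bar r,\bar t)$.
\end{lemma}

\begin{proof}
Let $\kappa_\tau(r,t)=\int\beta_r\,\Gamma_\tau*\beta_t$ and $n=N/2+1$. The Fourier transform of $\beta_r$ at a frequency of length $z$ is $c\,(rz)^{-N/2}J_{N/2}(rz)$, and its $r$-derivative is $-c\,z(rz)^{-N/2}J_n(rz)$. By Plancherel's formula and Weber's second exponential integral \cite[\S13.31]{Watson},
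\[
\partial_r\partial_t\kappa_\tau=\frac{c_N}{(rt)^{N/2}}\int_0^\infty e^{-\tau z^2}J_n(rz)J_n(tz)\,z\,dz=\frac{c_N}{2\tau(rt)^{N/2}}\,e^{-\frac{r^2+t^2}{4\tau}}I_n\Big(\frac{rt}{2\tau}\Big)>0 .
\]
Since $\partial_r\kappa_\tau\to0$ as $t\to\infty$, we have $D(\Gamma_\tau*\beta_t)(r)=\frac rN\int_t^\infty\partial_r\partial_t\kappa_\tau(r,t')\,dt'$. By \eqref{eq:heat}, this is \eqref{eq:kernel} for $g=\beta_t$, with $\mK(r,t)=N^{-2}rt\int\partial_r\partial_t\kappa_\tau\,d\nu(\tau)$. Letting $t\to0$ gives $\int\mK(r,|y|)|B_{|y|}|^{-1}dy=-DW(r)<\infty$. So \eqref{eq:kernel} extends to radial $g\in C_c$ by uniform approximation with step functions.

Now view the left-hand side of \eqref{eq:tangent} as a function of $(a,b)=(r^k,t^k)$. It is $C^1$, symmetric and homogeneous of degree one. Its $a$-derivative is $p\,r^{-k}D(W*\beta_t)(r)$. This derivative is homogeneous of degree zero and, by \eqref{eq:kernel}, increasing in $t$. It is therefore an increasing function of $a/b=(t/r)^{|k|}$. Hence the function is convex, and \eqref{eq:tangent} says that it lies above its tangent plane.
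\end{proof}

\begin{theorem}\label{thm:ineq}
Let $\mu\ge0$ and let $\bar\rho$ be a $\mu$-profile. Then $\mF_\mu[\rho]\ge\mF_\mu[\bar\rho]$ for every probability density $\rho\in L^m$. If $\mu>0$, then $\chi<\chi_c$ and equality holds only for $\rho=\bar\rho$. If $\mu=0$, then $\chi=\chi_c$, $\mF[\bar\rho]=0$, and equality holds only for translations and dilations of $\bar\rho$.
\end{theorem}

\begin{proof}
By the Riesz rearrangement inequality and its equality case \cite[Theorems 3.7 and 3.9]{LL}, we may assume that $\rho$ is radially non-increasing. Following \cite{DYY}, define the height $H(\eta)$, for $0<\eta<1$, by $\int\min\{\rho,H(\eta)\}=\eta$, and let $r(\eta)$ be the radius of the ball $\{\rho>H(\eta)\}$. Then
\[
H'=\frac1{|B_r|},\qquad \rho=\int_0^1\beta_{r(\eta)}\,d\eta,\qquad \mU[\rho]=mp\int_0^1H^{1/p}\,d\eta,\qquad \mV[\rho]=\frac N{N+2}\int_0^1r^2\,d\eta .
\]
Define $\bar H$ and $\bar r$ in the same way for $\bar\rho$, and put $z=(r/\bar r)^k$. Since $H'=z^p\bar H'$, Jensen's inequality gives
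\begin{equation}\label{eq:jensen}
H(\eta)^{1/p}\ge\bar H(\eta)^{m-2}\int_0^\eta z\,\bar H'.
\end{equation}
By the layer-cake formula and the continuity of $\bar\rho$,
\[
m\int_\eta^1\bar H^{m-2}=\int\big(\bar u-\bar u(\bar r(\eta))\big)_+\,dx=|B_{\bar r(\eta)}|\,D\bar u(\bar r(\eta)).
\]
Integrating \eqref{eq:jensen}, we obtain $\mU[\rho]\ge p\int_0^1z\,D\bar u(\bar r)\,d\eta$. Integrating \eqref{eq:tangent} over pairs of layers, we obtain $\mW[\rho]\ge2p\int_0^1z\,D\bar S(\bar r)\,d\eta$. In $B$ we have $D\bar u+2\chi D\bar S=\mu r^2/(N+2)$ by \eqref{eq:profile}. In particular $0\le-2\chi D\bar S\le D\bar u$, so both integrals are finite. Adding them gives
\[
\mF[\rho]\ge\frac{p\mu}{N+2}\int_0^1z\,\bar r^2\,d\eta,\qquad \mF_\mu[\rho]\ge\frac{N\mu}{N+2}\int_0^1\Big(\frac z{|k|}+\frac{z^{2/k}}2\Big)\bar r^2\,d\eta,
\]
with equality for $\rho=\bar\rho$. The bracket has a strict minimum at $z=1$, and equality in \eqref{eq:jensen} forces $z$ to be constant. This proves the inequality and identifies the equality cases. If $\mu=0$, we have found that $\min\mF=\mF[\bar\rho]=0$, so $\chi=\chi_c$. If $\mu>0$, we have found that $\mF>0$ everywhere, in particular at an optimiser of \eqref{eq:HLS}, so $\chi<\chi_c$.
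\end{proof}

\subsection{Densities with Small Dissipation}

The next result has to allow for concentration, since no bound on $\|\rho\|_m$ is available when $\chi>\chi_c$.

\begin{proposition}\label{prop:compact}
Let $(\rho_n)$ be a tight sequence of regular densities, and let $0\le\mu_n\to\mu$ with $\mI_{\mu_n}[\rho_n]\to0$. Assume that there are $\eps_0,r_0>0$ such that, for all $n$, $x$ and $r\le r_0$,
\begin{equation}\label{eq:H}
\int_{B_{2r}(x)}\rho_n\le\eps_0\quad\Longrightarrow\quad\rho_n\le r^{-N}\ \text{ in }B_{r/2}(x).
\end{equation}
Then a subsequence converges either narrowly to a Dirac mass, or in $L^1$ to a translate of a $\mu$-profile. If $\mu>0$, the profile is not translated.
\end{proposition}

For a uniformly bounded sequence, \eqref{eq:H} is automatic and the first alternative cannot occur.

\begin{proof}
We may assume that $\rho_n$ converges narrowly to a probability measure $\varrho$.

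\step{Step 1: symmetry.} Write $x=(x_1,x')$. For a.e.\ $x'$, the function $\rho_n(\cdot,x')$ is continuous and tends to zero at infinity. The set $\Sigma_n=\{(x,h):0<h<\rho_n(x)\}$, with Lebesgue measure, is a probability space. For $(x,h)\in\Sigma_n$, let $(c-l,c+l)$ be the component of $\{\rho_n(\cdot,x')>h\}$ which contains $x_1$, and let $P_n$ be the law of $(c,l,x')$. Given $(c,l,x')$, the variable $x_1$ is uniform on $(c-l,c+l)$. In particular $(P_n)$ is tight.

The pressure $u_n$ takes the same value at both ends of each such interval, so $\partial_1u_n$ has zero mean on it. Using \eqref{eq:heat}, where \eqref{eq:force} justifies Fubini's theorem, we obtain
\begin{align*}
\frac\pi2\,\mI_{\mu_n}[\rho_n]^{1/2}&\ge\int_{\Sigma_n}\arctan(c)\,(\xi_{\mu_n})_1\,dx\,dh\\
&=\chi\int_0^\infty\!\!\iint(\arctan c-\arctan\tilde c)\,\Xi_\tau\,dP_n\,dP_n\,d\nu(\tau)+\mu_n\int c\arctan c\,dP_n .
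\end{align*}
Here $\Xi_\tau$ is the mean of $-\partial_1\Gamma_\tau(x-\tilde x)$ as $x$ and $\tilde x$ range over the segments with parameters $(c,l,x')$ and $(\tilde c,\tilde l,\tilde x')$. It is bounded and continuous in these parameters, up to and including zero lengths. It has the strict sign of $c-\tilde c$, because averaging over a symmetric interval preserves the class of even functions with negative derivative on $(0,\infty)$. Both integrands are therefore non-negative. By Fatou's lemma, $c$ is almost surely constant under any limit point of $(P_n)$, and the constant is zero if $\mu>0$.

Thus $\varrho$ is a mixture of uniform measures on segments, possibly reduced to points, which are orthogonal to one hyperplane and centred on it. The same holds in every direction. Translate so that the hyperplanes found for the coordinate directions meet at the origin. Then $\varrho$ is even, so all the hyperplanes contain the origin. Hence $\Gamma_\tau*\varrho$ is radially non-increasing for every $\tau$. Letting $\tau\to0$, we get $\varrho=M\delta_0+\bar\rho\,dx$ with $\bar\rho$ radially non-increasing.

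\step{Step 2: the limit equation.} Suppose $M<1$. Let $\Omega=\RR^N$ if $M=0$, and $\Omega=\RR^N\setminus\{0\}$ otherwise. By \eqref{eq:H}, each $x\in\Omega$ is the centre of a ball on which the $\rho_n$ are uniformly bounded. Inside this ball, \eqref{eq:near} and \eqref{eq:force} show that $X_n(r)=\|\nabla\rho_n^{3/2}\|_{L^2(B_r(x))}$ satisfies $X_n(r)\le C\delta^sX_n(r+\delta)+C\delta^{k-1}$ for small $\delta$. By the absorption lemma, $\rho_n^{3/2}$ is bounded in $H^1_{loc}(\Omega)$. So $\rho_n\to\bar\rho$ in $L^m_{loc}(\Omega)$.

We pass to the limit in \eqref{eq:weak} for $\varphi\in C_c^\infty(\Omega)$; the region $|x-y|<\delta$ contributes $O(\delta^s)$ uniformly in $n$. Being monotone, $\bar\rho$ is locally bounded and of locally bounded variation in $\Omega$. Hence $\bar S=W*\bar\rho\in W^{1,1}_{loc}(\Omega)$, and the limit equation reads
\[
\nabla\bar\rho^m=-\bar\rho\,\nabla\Psi\quad\text{in }\Omega,\qquad \Psi=2\chi\bar S+2\chi MW+\frac\mu2|x|^2 .
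\]
It follows that $\bar\rho$ is continuous away from the origin, and that $\bar u+\Psi$ is constant on the non-empty set $\{\bar\rho>0\}\setminus\{0\}$. If $M>0$, then $\bar u\ge c|x|^k$ near the origin, that is $\bar\rho\ge c|x|^{-N}$, which is not integrable. So $M=0$, $\bar\rho$ is bounded, and $\rho_n\to\bar\rho$ in $L^1$ by tightness. Since $\Psi$ is radially non-decreasing, \eqref{eq:profile} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Proposition \ref{prop:compact}, applied to a constant sequence, shows that a stationary state of $\mF_\mu$ is a $\mu$-profile, up to a translation if $\mu=0$. Theorem \ref{thm:ineq} then gives every assertion except existence. Existence was proved in \cite{CCH1}, and is obtained again in Section \ref{sec:LTA}.
\end{proof}

\subsection{Linearisation around the Stationary Density}

Fix a $\mu$-profile $\bar\rho$ with $\mu\in\{0,1\}$. Let $b=U''(\bar\rho)=m\bar\rho^{m-2}$, which is radially increasing in $B$. For $f$ vanishing outside $B$, set
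\[
Lf=bf+2\chi W*f,\qquad \mQ(f)=\int_Bf\,Lf,\qquad \mJ(f)=\int_B\bar\rho\,|\nabla Lf|^2,
\]
with $\mJ(f)=\infty$ if $Lf\notin H^1_{loc}(B)$. The form $\mQ$ is continuous on $L^2(B,b\,dx)$.

\begin{lemma}[Non-Degeneracy]\label{lem:linear}
Let $f\in L^2(B,dx/\bar\rho)$ satisfy $\int f=0$ and $\int xf=0$. Then $f=0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\mu=0$, $\mJ(f)=0$ and $\int|x|^2f=0$;
\item[(ii)] $\mu=1$ and $\mJ(f)\le\mQ(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_{\rm tr}=-\partial_1\bar\rho$ and $f_{\rm dil}=\dv(x\bar\rho)$. Differentiating \eqref{eq:profile} along translations and dilations gives
\[
Lf_{\rm tr}=\mu x_1,\qquad Lf_{\rm dil}=\text{const}-\tfrac12q\mu|x|^2\qquad\text{in }B.
\]
We use the ground state representation. If $\mK_0>0$ is a symmetric kernel, $w_0>0$ and $\mK_0w_0\le bw_0$, then for $w\in L^2(b\,dx)$,
\begin{equation}\label{eq:gsr}
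\int w\,(bw-\mK_0w)=\int\frac{bw_0-\mK_0w_0}{w_0}\,w^2+\frac12\iint\mK_0\,w_0(x)w_0(y)\Big|\frac w{w_0}(x)-\frac w{w_0}(y)\Big|^2 .
\end{equation}

\step{Step 1: $f$ odd in $x_1$.} On $B\cap\{x_1>0\}$ we have $L=b-\mK_0$, where $\mK_0(x,y)=2\chi(W(x-y^*)-W(x-y))>0$. Take $w_0=f_{\rm tr}$ in \eqref{eq:gsr}. Unless $f$ is a multiple of $f_{\rm tr}$, we get
\[
\mQ(f)>\mu\int_B\frac{|x_1|}{|\partial_1\bar\rho|}f^2 .
\]
The odd function $g=Lf$ satisfies $g^2\le x_1\int_0^{x_1}(\partial_1g)^2$ for $x_1>0$, and therefore $\int_Bg^2|\partial_1\bar\rho|/|x_1|\le\mJ(f)$. If $\mu=1$, the Cauchy--Schwarz inequality applied to $\mQ(f)=\int fg$ gives $\mQ(f)<\mJ(f)$.

\step{Step 2: $f$ radial with $\int f=0$.} For radial $f,g\in L^2(B)$ with $\int f=0$ we have
\begin{equation}\label{eq:isometry}
\int_Bfg=\int_BDf\,Dg .
\end{equation}
Indeed, $fg-Df\,Dg$ is the derivative of $|B_r|\int f\beta_r\int g\beta_r$ with respect to $|B_r|$. If $f$ is also continuous and $w=Df$, then $w=0$ outside $B$ and $\int f\beta_t=\int_{|y|>t}w(y)|B_{|y|}|^{-1}dy$. An integration by parts in $\int_{B_r}bf$ and \eqref{eq:kernel} give $DLf=bw-\mK_0w$ in $B$, where now
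\[
\mK_0(x,y)=2\chi\mK(|x|,|y|)+\frac1{|B_{|x|}||B_{|y|}|}\int_0^{\min\{|x|,|y|\}}|B_t|\,b'(t)\,dt>0 .
\]
The function $w_0=Df_{\rm dil}=r|\bar\rho'|$ is positive, and $bw_0-\mK_0w_0=q\mu r^2/(N+2)$. For $f\in C_c(B)$, \eqref{eq:isometry} shows that $\mQ(f)$ equals \eqref{eq:gsr}. By density and Fatou's lemma, $\mQ(f)$ is at least the right-hand side of \eqref{eq:gsr} for general $f$. Thus
\[
\mQ(f)\ge q\mu\int_B\frac{r\,(Df)^2}{(N+2)|\bar\rho'|},
\]
with strict inequality unless $f$ is a multiple of $f_{\rm dil}$. On the other hand, $Dg(r)=-r^{-N}\int_0^rt^Ng'\,dt$. Hence $(N+2)r^{N-2}(Dg)^2\le\int_0^rt^{N-1}g'^2\,dt$, and
\[
\int_B\frac{(N+2)|\bar\rho'|}r(Dg)^2\le\int_B\bar\rho\,|\nabla g|^2 .
\]
Apply this, \eqref{eq:isometry} and the Cauchy--Schwarz inequality to bounded truncations $g$ of $Lf$. If $\mu=1$ and $f\ne0$, we obtain $\mJ(f)\ge q\mQ(f)>\mQ(f)$.

\step{Step 3.} Expand $f$ in spherical harmonics. The forms $\mQ$ and $\mJ$ are diagonal, and their values on a component do not change if the harmonic is replaced by another one of the same degree and norm. In each positive degree we may choose one which is odd in $x_1$. A non-zero component obtained in this way is not a multiple of $f_{\rm tr}$, since $\int xf=0$ and $\int x_1f_{\rm tr}=1$. In case (ii), every non-zero component therefore has $\mJ>\mQ$, so $f=0$. In case (i), $Lf$ is constant, so $\mQ(f)=0$ and $f$ is a multiple of $f_{\rm dil}$. Since $\int|x|^2f_{\rm dil}=-2\mV[\bar\rho]\neq0$, again $f=0$.
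\end{proof}

To use this lemma we must control what happens near the free boundary of $\bar\rho$. The right quantity turns out to be the Hellinger distance. For a density $\rho$, put
\[
e=\sqrt\rho-\sqrt{\bar\rho},\qquad h=U(\rho)-U(\bar\rho)-U'(\bar\rho)(\rho-\bar\rho).
\]
Then
\begin{equation}\label{eq:expand}
\mF_\mu[\rho]-\mF_\mu[\bar\rho]=\int h+\int\psi_+\rho+\chi\mW[\rho-\bar\rho],\qquad 0\le h\le C(\rho+\bar\rho)^{m-1}e^2 .
\end{equation}
We write $\|g\|_*=\|(1+|x|)^{-1}g\|_2$.

\begin{proposition}\label{prop:lin}
Let $\rho_n$ be regular and uniformly bounded. Assume that $\eps_n=\|e_n\|_2>0$ tends to zero, and that $\xi_n=\xi_\mu[\rho_n]$ satisfies $\|\sqrt{\rho_n}\,\xi_n\|_*=O(\eps_n)$. Then, along a subsequence, $(\rho_n-\bar\rho)/\eps_n$ converges in $L^1(\RR^N)$ to some $f\in L^2(B,dx/\bar\rho)$, extended by zero. Moreover, for every $R\ge\bar R$:
\begin{enumerate}
\item[(a)] $2\int_Bh_n+2\chi\mW[\rho_n-\bar\rho]=\eps_n^2(\mQ(f)+o(1))$, and $\int_{B_R\setminus B}\rho_n^m=o(\eps_n^2)$;
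\item[(b)] $\mJ(f)\le\liminf\eps_n^{-2}\int_B\rho_n|\xi_n|^2$;
\item[(c)] if $f=0$ and $\|\sqrt{\rho_n}\,\xi_n\|_*=o(\eps_n)$, then $\int_{B_R}e_n^2=o(\eps_n^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $n$, and put $v=\rho-\bar\rho$, $\Theta=\rho^{3/2}-\bar\rho^{3/2}$ and
\[
\mG=\sqrt\rho\,(\nabla u+\nabla\psi)=\sqrt\rho\,\xi-2\chi\sqrt\rho\,(\nabla S-\nabla\bar S).
\]
Note that $\|v\|_1+\|v\|_2+\|\Theta\|_2\le C\eps$.

\step{Step 1: a gradient estimate.} We have
\[
\tfrac{2m}3\nabla\Theta=\rho^{2-m}\mG-(\rho^{5/2-m}-\bar\rho^{5/2-m})\nabla\psi .
\]
Since $5/2-m>1/2$, it follows that $\|\nabla\Theta\|_*\le C(\|\mG\|_*+\eps)$. The function $\lambda(a,a')=a+a'-aa'/(a+a')$ is Lipschitz on $[0,\infty)^2$, is at least $a$, and satisfies $a^3-a'^3=\lambda(a,a')(a^2-a'^2)$. With $\lambda=\lambda(\sqrt{\rho(x)},\sqrt{\rho(y)})$, and $\bar\lambda$ defined likewise from $\bar\rho$, we have
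\[
\lambda\,(v(y)-v(x))=\Theta(y)-\Theta(x)+(\bar\lambda-\lambda)(\bar\rho(y)-\bar\rho(x)).
\]
As $\bar\rho$ is Lipschitz,
\[
\sqrt{\rho(x)}\,|v(y)-v(x)|\le|\Theta(y)-\Theta(x)|+C|x-y|\,(|e(x)|+|e(y)|).
\]
As in \eqref{eq:near}, this gives $\|\sqrt\rho\,\mN_\delta v\|_*\le C\delta^s(\|\mG\|_*+\eps)$ for $\delta\le1$. We insert this in the second expression for $\mG$ and absorb. For all small $\delta$,
\begin{equation}\label{eq:G}
\|\mG\|_*\le2\|\sqrt\rho\,\xi\|_*+C\delta^s\eps+C\delta^{k-1}\|v\|_1 .
\end{equation}

\step{Step 2: convergence and (a).} By Step 1, $\Theta/\eps$ is bounded in $H^1_{loc}(\RR^N)$. Along a subsequence it converges in $L^2_{loc}$ and a.e., and $\rho\to\bar\rho$ a.e. Since $\Theta=(\rho+\sqrt{\rho\bar\rho}+\bar\rho)\,e$, the functions $e/\eps$ converge in $L^2_{loc}(B)$ and a.e.\ in $B$ to some $e_\infty\in L^2(B)$. Hence $v/\eps=(2\sqrt{\bar\rho}\,e+e^2)/\eps$ converges to $f=2\sqrt{\bar\rho}\,e_\infty$ in $L^1$, and by interpolation in $L^m$. By \eqref{eq:HLS}, $\mW[v]/\eps^2\to\mW[f]$.

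Next, $h\le C|\Theta|^{m-1}|e|^{3-m}$ by \eqref{eq:expand}, so $h/\eps^2$ is uniformly integrable on $B_R$ by H\"older's inequality. In $B$ it converges a.e.\ to $bf^2/2$. Outside $B$ it equals $p\rho^{m-1}(e/\eps)^2$, which tends to zero in measure. Vitali's theorem gives (a).

\step{Step 3: proof of (b).} Let $\varphi$ be Lipschitz with compact support in $B$. Subtract \eqref{eq:weak} for $\bar\rho$ from \eqref{eq:weak} for $\rho$. We have $\rho^m-\bar\rho^m=\bar\rho\,bv+(m-1)h$ and $\nabla\psi=-b\nabla\bar\rho$ in $B$. The part of the double integral which is quadratic in $v$ is $O(\eps^2)$ by \eqref{eq:HLS}. Therefore
\[
\frac1\eps\int\rho\,\xi\cdot\varphi\longrightarrow-\int_BLf\,\dv(\bar\rho\varphi),
\]
and (b) follows by the Cauchy--Schwarz inequality and duality.

\step{Step 4: a non-linear Hardy inequality, and (c).} Let $g(t)=(t_+/(mp))^{p/2}$, so that $g(u)=\sqrt\rho$. Since $p>1$, we have $g'\in L^2_{loc}(\RR)$. Hence
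\[
A(u,w)=\int_0^\infty\big(g(u-t)-g(w-t)\big)^2dt
\]
is $C^1$ on $[0,\infty)^2$, with $A_w(u,0)=0$ and
\[
A_u+A_w=(g(u)-g(w))^2,\qquad A_u=2\int_0^ug'(t)\big(g(t)-g(t+w-u)\big)dt .
\]
We claim that $|A_u|\le Cg(u)|g(u)-g(w)|$. By homogeneity we may take $u=1$. For $w\ge2$, use $|A_u|\le2g(1)g(w)$. For $w\le2$, use $|g(t)-g(t+w-1)|\le C|w-1|(1+t^{p/2-1})$ and $p>1$.

The quotient $A_u/g(u)$ is continuous up to $u=0$. So $A(u,\bar u)$ is a $C^1$ function of $\rho^{m-1/2}$ and $\bar u$, and the chain rule gives
\[
e^2\nabla\psi=-\nabla\big[A(u,\bar u)\big]+\frac{A_u}{g(u)}\,\mG,\qquad \Big|\frac{A_u}{g(u)}\Big|\le C|e| .
\]
Integrate this against $z(x)=x\,\big(\max\{|x|,\bar R/2\}^{-N}-(2R)^{-N}\big)_+$. The function $z\cdot\nabla\psi$ is non-negative, and bounded away from zero on $B_R\setminus B_{\bar R/2}$. Outside $B_{\bar R/2}$ we have $A\dv z\le0$, and inside it $A\le Ce^2$. We conclude that
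\[
\int_{B_R}e^2\le C_R\int_{B_{\bar R/2}}e^2+C_R\,\eps\,\|\mG\|_* .
\]
Under the assumptions of (c), the first term is $o(\eps^2)$ because $e_\infty=0$. Also $\|v\|_1=o(\eps)$, so $\|\mG\|_*=o(\eps)$ by \eqref{eq:G}, where $\delta$ is arbitrarily small.
\end{proof}

\section{Long-Time Asymptotics}\label{sec:LTA}

We now prove Theorem \ref{thm:main}. Let $\sigma^2=\mV[\rho]$ and $\hat\rho=\sigma^N\rho(t,\sigma\,\cdot)$. As in \cite{CG,CCH2}, we follow the quantities
\[
\omega=\sigma^q,\qquad \hat F=\mF[\hat\rho]=\sigma^{-k}\mF[\rho],\qquad \hat I=\mI_0[\hat\rho]=\sigma^{2-2k}\mI_0[\rho].
\]
By \eqref{eq:energy} and the identity $\int\rho\,\xi_0\cdot x=-|k|\mF[\rho]$,
\begin{equation}\label{eq:omega}
\dot\omega=q|k|\hat F,\qquad -\omega\frac{d\hat F}{dt}=\hat I-k^2\hat F^2=\mI_{|k|\hat F}[\hat\rho].
\end{equation}
Suppose that $\mF[\rho(t)]\ge0$ at all times. Then $\omega$ is non-decreasing, concave and Lipschitz. If moreover $T_*=\infty$, then $\int^\infty dt/\omega=\infty$. So there are times $t_n\to\infty$ at which $\rho$ is regular and
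\begin{equation}\label{eq:PS}
\mI_{\mu_n}[\hat\rho(t_n)]\to0,\qquad \mu_n=|k|\hat F(t_n)\to|k|\lim_{t\to\infty}\hat F(t)\ge0 .
\end{equation}
We fix a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$.

\subsection{The Critical Case $\chi=\chi_c$}

Here $\mF\ge0$. For large $K$, define the mass of the tail,
\[
M_K(t)=\int_{|x|>K}\hat\rho(t)\le K^{-2}.
\]
We write $\eta_K$ for any quantity which does not depend on time and tends to zero as $K\to\infty$. Constants $c,C$ do not depend on $K$.

Let $\ell=\min\{|x|,t^{1/q}\}$. Since $\sigma$ is non-decreasing, the mass outside $B_{K\sigma(t)/4}$ is at most $16K^{-2}$ at all times before $t$. Lemma \ref{lem:smooth} with $r=\ell/2$ gives
\begin{equation}\label{eq:tail}
\rho(t,x)\le\eta_K\,\ell^{-N}\qquad\text{for }|x|\ge K\sigma(t)/2 .
\end{equation}
Fix $t_1\in(0,T_*/2)$. For $t\ge t_1$ we have $\omega\le Ct$, so $\hat\rho\le\eta_K$ outside $B_{K/2}$.

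\begin{proposition}\label{prop:crit1}
The solution is global, $\hat\rho$ is uniformly bounded, $\hat F\to0$, and $\hat\rho(t)\to\bar\rho$ in $\bW$ and in $L^1$. Moreover, for all large $K$,
\begin{equation}\label{eq:lower}
M_K(t)\le C\hat F(t)\qquad\text{for }t\ge t_1 .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: proof of \eqref{eq:lower}.} For $|x|\ge K$ we have $|W*\hat\rho(x)|\le\eta_K$, because $\hat\rho\le\eta_K$ outside $B_{K/2}$. Applying \eqref{eq:HLS} to $\hat\rho1_{B_K}$, we get
\[
\hat F\ge\big(1-(1-M_K)^{2-m}\big)\,\mU[\hat\rho1_{B_K}]-\eta_KM_K .
\]
Since $B_2$ carries at least $3/4$ of the mass, $\mU[\hat\rho1_{B_K}]\ge c$. This gives \eqref{eq:lower}.

\step{Step 2: compactness.} Let $t_1\le t\le t_2<T_*$, and use the convex test function $(|x|-K\sigma(t_2))_+^2$. By \eqref{eq:weak}, \eqref{eq:lower} and \eqref{eq:energy},
\[
\frac d{dt}\int(|x|-K\sigma(t_2))_+^2\,\rho\le2N\int_{|x|>K\sigma(t)}\rho^m\le\eta_K\sigma^kM_K\le\eta_K\frac d{dt}\sigma^2 .
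\]
Hence $\int(|x|-K)_+^2\hat\rho(t_2)\le\int(|x|-K)_+^2\hat\rho(t_1)+\eta_K$. The family $\{\hat\rho(t):t\ge t_1\}$ is thus relatively compact for $\bW$. Its closure consists of centred measures with second moment one, so it contains no Dirac mass. By compactness, there are $r,c_0>0$ such that every cube of side $r$ has $\hat\rho(t)$-mass at most $1-c_0$.

\step{Step 3: boundedness.} Away from Dirac masses, \eqref{eq:HLS} can be improved (compare \cite{BCL,EFS}). Tile $\RR^N$ by cubes of side $r$, with a uniformly distributed random shift. Two points at distance at most $\delta r$ lie in the same cube with probability at least $1-N\delta$. Applying \eqref{eq:HLS} in each cube and averaging, we find
\[
\hat F\ge\Big(1-\frac{(1-c_0)^{2-m}}{1-N\delta}\Big)\mU[\hat\rho]-C(\delta r)^k .
\]
Taking $\delta$ small shows that $\|\hat\rho(t)\|_m$ is bounded. For $t\ge2t_1$ we have $\omega\ge\omega(t)/2$ on $[t/2,t]$. By H\"older's inequality, Lemma \ref{lem:smooth} then applies at every point, with radius a small fixed multiple of $\sigma(t)$. So $\hat\rho$ is uniformly bounded, and $T_*=\infty$.

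\step{Step 4: convergence.} By \eqref{eq:PS} and Proposition \ref{prop:compact}, there is a $\mu$-profile with $\mu=|k|\lim\hat F$. Theorem \ref{thm:ineq} forces $\mu=0$. Now let $\hat\rho(t_n')$ converge for $\bW$, where $t_n'\to\infty$. The interaction energies converge because of the uniform bound, and $\mU$ is lower semicontinuous. The limit thus has $\mF\le0$, and equals $\bar\rho$ by Theorem \ref{thm:ineq}. In addition $\mU[\hat\rho(t_n')]\to\mU[\bar\rho]$, so the convergence is strong in $L^m$ and hence in $L^1$.
\end{proof}

Let $\gamma$ be the constant in \eqref{eq:profile} for $\bar\rho$. Integrating \eqref{eq:profile} against $\bar\rho$ and using $\mF[\bar\rho]=0$ gives $\gamma=(2-m)\,\mU[\bar\rho]$, that is,
\begin{equation}\label{eq:gamma}
|k|\gamma=(N+k)\|\bar\rho\|_m^m .
\end{equation}
The next lemma says that, to leading order, the energy is $\gamma$ times the mass of the tail.

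\begin{lemma}\label{lem:crit2}
For every large $K$ there is $t_K$ such that, for $T\ge t_0\ge t_K$,
\[
\int_{t_0}^{2T}M_K\,dt\le C\omega(T),\qquad \int_{t_0}^{2T}\big(|\hat F-\gamma M_K|+M_K-M_{2K}\big)\,dt\le\eta_K\,\omega(T).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:lower}, \eqref{eq:omega} and $\omega(2T)\le2\omega(T)$.

Let $a(t)$ and $\lambda(t)^2$ be the mean and variance of the normalised restriction of $\hat\rho(t)$ to $B_{2\bar R}$. Then $a\to0$ and $\lambda\to1$. Put $\rho^\sharp(x)=\lambda^N\hat\rho(a+\lambda x)$ and $\Omega_R=\{|a+\lambda x|<R\}$. For large $t$ we have $B\subset\Omega_{2\bar R}$ and
\begin{equation}\label{eq:orth}
\int_{\Omega_{2\bar R}}x\,(\rho^\sharp-\bar\rho)=0,\qquad \int_{\Omega_{2\bar R}}(|x|^2-1)(\rho^\sharp-\bar\rho)=0 .
\end{equation}
Let $e=\sqrt{\rho^\sharp}-\sqrt{\bar\rho}$ and $X=\int_{\Omega_{2K}}e^2$, so that $M_K-M_{2K}\le X$ and $\|e\|_2^2\le X+M_K$. We claim that
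\begin{equation}\label{eq:X}
X\le C_K\hat I+M_K/K\qquad\text{for a.e.\ large }t .
\end{equation}
Otherwise there are times $t_n\to\infty$ at which $\rho$ is regular and $X>n\hat I+M_K/K$. At these times $\eps_n=\|e\|_2$ satisfies $\eps_n^2\le(1+K)X$ and $\hat I=o(\eps_n^2)$. Apply Proposition \ref{prop:lin} to $\rho^\sharp(t_n)$. By part (b) and \eqref{eq:orth}, the limit $f$ satisfies the assumptions of Lemma \ref{lem:linear}(i), so $f=0$. Part (c) then gives $X=o(\eps_n^2)$, a contradiction.

Now evaluate $\mF[\rho^\sharp]=\lambda^{-k}\hat F$ by \eqref{eq:expand}. The integral of $h+\psi_+\rho^\sharp$ over $\Omega_K$ is at most $CX$. Outside $\Omega_K$ we have $h\le\eta_K\rho^\sharp$ and $|\psi_+-\gamma|\le\eta_K$. Splitting $\rho^\sharp-\bar\rho$ in the same way and using \eqref{eq:HLS}, we get $|\mW[\rho^\sharp-\bar\rho]|\le CX+CM_K^{3-m}$. Together with \eqref{eq:X}, this yields
\[
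|\hat F-\gamma M_K|+M_K-M_{2K}\le C_K\hat I+\eta_KM_K\qquad\text{for a.e.\ large }t .
\]
Finally, \eqref{eq:omega} gives $\int_{t_0}^{2T}\hat I\,dt\le4\hat F(t_0)\,\omega(T)$, and $\hat F(t_0)\to0$ as $t_0\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}(i)]
Let
\[
\theta(x)=\frac{|x|^q}{2\chi q},\qquad\text{so that}\qquad2\chi\nabla W\cdot\nabla\theta=1 .
\]
This is the time which a particle at $x$ needs to reach a unit mass at the origin. We compare $\omega(T)$ with
\[
\mathcal M(T)=q|k|\gamma\int\min\{\theta,T\}\,\rho_0 ,
\]
which by \eqref{eq:gamma} is the right-hand side of \eqref{eq:law} at time $T$.

Fix $\delta\in(0,1)$. In Steps 1 and 2, $C$ and $\eta_K$ may depend on $\delta$, but not on $T$. Let $G(y)=TG_1(y/T)$, where $G_1$ is smooth and concave, $G_1(y)=y$ on $[0,1]$, and $G_1$ is constant on $[1+\delta,\infty)$. Since $\dot\omega\to0$, we can choose $t_0\ge t_K$ such that, for $t\ge t_0$, we have $K^q\dot\omega\le1$, and $\theta\le t$ on $B_{2K\sigma(t)}$. Let $T\ge t_0$.

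\step{Step 1: the tail is transported by the field of a point mass.} Let $\alpha=|k|/q\in(0,1)$ and $a\in\{\alpha,1\}$. For $t_0\le t\le2T$ define
\[
g(t,\theta)=t^{1-a}\big(G(\theta+t)^a-G(t)^a\big),\qquad \phi(t,x)=\zeta\Big(\frac{|x|}{K\sigma(t)}\Big)\,g(t,\theta(x)).
\]
Then $g\ge0$, $g(t,0)=0$, $g(2T,\cdot)=0$ and $|g_\theta|+\theta|g_{\theta\theta}|\le C1_{\theta\le2T}$. Consequently
\[
|\nabla\phi|\le C|x|^{1-k},\qquad|\nabla^2\phi|\le C\min\{|x|,T^{1/q}\}^{|k|}.
\]
We claim that
\begin{equation}\label{eq:transport}
\Big|\frac d{dt}\int\phi\rho-\int_{|x|>K\sigma}(g_t-g_\theta)\rho\Big|\le\eta_K\mE+C(M_K-M_{2K}),
\end{equation}
where
\[
\mE(t)=\int_{|x|>K\sigma}\Big(1+\Big(\frac{\min\{\theta,T\}}t\Big)^\alpha\Big)\rho .
\]
Note that the weight in $\mE$ is at least $c\,\ell^k\min\{|x|,T^{1/q}\}^{|k|}$.

To prove the claim, use \eqref{eq:weak} with $\varphi=\nabla\phi$. The diffusion term is at most $\eta_K\mE$ in absolute value, by \eqref{eq:tail}. Write the double integral as twice the integral over $|y|<|x|$. Only $|x|>K\sigma$ contributes, and we distinguish two regions.

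The region $|y|\le\sqrt K\sigma$ has mass at least $1-1/K$. In it, $\varphi(y)=0$ and $|\nabla W(x-y)-\nabla W(x)|\le\eta_K|x|^{k-1}$. Its contribution to $\frac d{dt}\int\phi\rho$ is therefore $-2\chi\int\rho\nabla W\cdot\nabla\phi$, up to an error $\eta_KM_K$.

In the region $\sqrt K\sigma<|y|<|x|$, we use $|\varphi(x)-\varphi(y)|\le C|x-y|\min\{|x|,T^{1/q}\}^{|k|}$ and
\[
\int_{|y|>\sqrt K\sigma}|x-y|^k\rho(y)\,dy\le\eta_K\ell^k .
\]
The last bound follows from \eqref{eq:tail} where $|x-y|<\ell/2$, and from $M_{\sqrt K}\le1/K$ elsewhere. So this region contributes at most $\eta_K\mE$.

Finally, $\partial_t\phi-2\chi\nabla W\cdot\nabla\phi=g_t-g_\theta$ for $|x|>2K\sigma$. On $K\sigma<|x|<2K\sigma$ both sides are bounded by $C$, by the choice of $t_0$. This proves \eqref{eq:transport}.

\step{Step 2: integration in time.} For $a=\alpha$ we have $g_t-g_\theta\ge(1-\alpha)(\min\{\theta,T\}/t)^\alpha-C$. Integrate \eqref{eq:transport} over $[t_0,2T]$, and use $\phi(t_0)\ge0=\phi(2T)$ and Lemma \ref{lem:crit2}. For large $K$ this gives $\int_{t_0}^{2T}\mE\,dt\le C\omega(T)$.

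For $a=1$ we have $g_t-g_\theta=-G'(t)$. Integrating \eqref{eq:transport} again, and using Lemma \ref{lem:crit2} and \eqref{eq:omega}, we obtain
\[
\Big|q|k|\gamma\int\phi(t_0)\rho(t_0)-\int_{t_0}^{2T}G'\dot\omega\,dt\Big|\le\eta_K\,\omega(T).
\]
Now fix $K$ such that $\eta_K\le\delta$; this also fixes $t_0$. Then $\phi(t_0)-G(\theta)$ is bounded independently of $T$. By the concavity of $\omega$,
\[
\omega(T)\le\omega(t_0)+\int_{t_0}^{2T}G'\dot\omega\,dt\le\omega((1+\delta)T)\le(1+\delta)\,\omega(T).
\]

\step{Step 3: back to the initial time.} The function $\Phi=1+G(\theta(x))$ satisfies $|\nabla\Phi(x)|+\sup_{B_1(x)}|\nabla^2\Phi|\le C\Phi(x)^{1-1/q}$. Split the double integral in \eqref{eq:weak} at $|x-y|=1$. Since $\rho$ is bounded, Jensen's inequality shows that $y(t)=\int\Phi\rho(t)$ satisfies $|\dot y|\le Cy^{1-1/q}$, with $C$ independent of $T$. Hence $|y(t_0)-y(0)|\le\delta y(0)+C_\delta$. Also $\min\{\theta,T\}\le G(\theta)\le(1+\delta)\min\{\theta,T\}$.

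Combining these estimates, we get
\[
|\omega(T)-\mathcal M(T)|\le3\delta\,\big(\omega(T)+\mathcal M(T)\big)+C_\delta\qquad\text{for all }T\ge t_0 .
\]
As $\delta$ is arbitrary, $\omega$ is bounded if and only if $\mathcal M$ is, that is, if and only if $\int|x|^q\rho_0<\infty$. Otherwise $\omega\sim\mathcal M$.
\end{proof}

\subsection{The Sub-Critical Case $\chi<\chi_c$}

The tail and the core relax by different mechanisms. To reach the optimal rate, we add to the energy a multiple of the second moment of the mass outside the support of $\bar\rho$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
\step{Step 1: convergence without rate.} Since $\mF_1[\tilde\rho]$ is non-increasing and $\chi<\chi_c$, both $\mU[\tilde\rho]$ and $\mV[\tilde\rho]$ are bounded. In original variables, $\|\rho(t)\|_m^m\le C(1+t)^{k/q}$. H\"older's inequality and Lemma \ref{lem:smooth}, with $r$ a small multiple of $t^{1/q}$, give $\|\rho(t)\|_\infty\le Ct^{-N/q}$. So $T_*=\infty$ and $\tilde\rho$ is uniformly bounded. From now on we write $\rho$ for $\tilde\rho$ and $\xi$ for $\xi_1$.

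Choose $t_n\to\infty$ with $\mI_1[\rho(t_n)]\to0$. By Proposition \ref{prop:compact}, a subsequence converges in $L^1$ to a $1$-profile $\bar\rho$, so that $\mF[\rho(t_n)]\to\mF[\bar\rho]$. Moreover $\mV-|k|\mF=\int\rho\,\xi\cdot x$ tends to zero along $t_n$ and vanishes at $\bar\rho$. Hence $E(t)=\mF_1[\rho(t)]-\mF_1[\bar\rho]$ decreases to zero. By Theorem \ref{thm:ineq} and the lower semicontinuity of $\mU$ and $\mV$, it follows as in Proposition \ref{prop:crit1} that $\rho(t)\to\bar\rho$ in $L^1$ and in $\bW$. Lemma \ref{lem:smooth} then shows that
\begin{equation}\label{eq:far}
\|\rho(t)\|_{L^\infty(|x|>2\bar R)}\to0 .
\end{equation}

\step{Step 2: the rate.} Let $d=(|x|-\bar R)_+$, $\varphi=\nabla(d^2/2)$, and
\[
Y=\int d^2\rho,\qquad Y_1=\int d\,\rho,\qquad I'=\int\rho\,|\xi-\varphi|^2 .
\]
Then $\dot Y=-2\int\rho\,\xi\cdot\varphi$ and $-\dot E=I'+2\int\rho\,\xi\cdot\varphi-Y$. Since $d^2$ is convex, \eqref{eq:weak} gives
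\[
\int\rho\,\xi\cdot\varphi\ge Y+\bar RY_1-N\int_{B^c}\rho^m .
\]
As $\nabla\bar S$ is bounded, there is $\Lambda>0$ with $\psi_+\le d^2/2+\Lambda\bar R\,d$. Using \eqref{eq:expand}, we find that the terms in $Y$ cancel in the following estimate:
\begin{equation}\label{eq:lyap}
\Big(\frac d{dt}+2\Big)(E+\Lambda Y)\le-I'-2\bar RY_1+2\int_Bh+2\chi\mW[\rho-\bar\rho]+C\int_{B^c}\rho^m .
\end{equation}

We claim that the right-hand side is non-positive for a.e.\ large $t$. Suppose that it is positive at times $t_n\to\infty$ at which $\rho$ is regular. Then $\eps_n=\|\sqrt{\rho(t_n)}-\sqrt{\bar\rho}\|_2$ is positive and tends to zero, and $I'+Y_1=O(\eps_n^2)$. Since $\|\sqrt\rho\,\xi\|_*^2\le2I'+2Y_1$, Proposition \ref{prop:lin} applies. The limit $f$ has $\int f=0$. It also has $\int xf=0$, because $\rho$ is centred and $\int_{B^c}|x|\rho\le\bar R\eps_n^2+Y_1$. By part (a) and \eqref{eq:far},
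\[
I'+2\bar RY_1\le\eps_n^2\,(\mQ(f)+o(1)).
\]
Since $\varphi=0$ in $B$, part (b) gives $\mJ(f)\le\mQ(f)$. So $f=0$ by Lemma \ref{lem:linear}(ii), and $I'+Y_1=o(\eps_n^2)$. By part (c), $\eps_n^2\le\int_{B_{2\bar R}}e^2+Y_1/\bar R=o(\eps_n^2)$. This contradiction proves the claim.

Thus $E(t)\le Ce^{-2t}$. Since $\bW(\rho(t),\rho(t+1))^2\le E(t)$, summing over unit time intervals gives $\bW(\rho(t),\bar\rho)\le Ce^{-t}$.

\step{Step 3: optimality.} Suppose that $\bW(\rho(t),\bar\rho)\le Ce^{-at}$ with $1<a<2$. Then $Y(t)\le Ce^{-2at}$. For $0\le t\le T$, the function $\phi=\zeta(e^{t-T}|x|/2\bar R)$ satisfies $\partial_t\phi=x\cdot\nabla\phi$. Since $\rho$ and $S$ are bounded, \eqref{eq:weak} gives
\[
\Big|\frac d{dt}\int\phi\rho\Big|\le Ce^{2(t-T)}\int_{|x|>2\bar Re^{T-t}}\rho\le Ce^{4(t-T)}Y(t).
\]
Integrating over $[0,T]$, we get $\int_{|x|>4\bar Re^T}\rho_0\le Ce^{-2aT}$ for all $T$. This fails for every $a>1$ if $\rho_0$ behaves like $|x|^{-N-2}(\log|x|)^{-2}$ at infinity.
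\end{proof}

\subsection{The Super-Critical Case $\chi>\chi_c$}

By Theorem \ref{thm:ineq}, there is now no $\mu$-profile for any $\mu\ge0$. We show that a global solution would produce one, either at the scale of its second moment or at a smaller scale.

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Suppose that $T_*=\infty$. Then $\mF[\rho(t)]\ge0$ for all $t$, since otherwise \eqref{eq:energy} would make the second moment negative. Take $t_n\ge1$ and $\mu_n$ as in \eqref{eq:PS}, and let $\rho_n=\hat\rho(t_n)$ and $\sigma_n=\sigma(t_n)$.

\step{Step 1: smoothing at a fixed time.} Let $r$ be small, independently of $n$, and let $t_n-(r\sigma_n)^q\le t\le t_n$. Then $t\ge t_n/2$, so $\omega(t)\ge\omega(t_n)/2$ and $\mF[\rho(t)]\le C\sigma_n^k$. By \eqref{eq:energy},
\[
\bW(\rho(t),\rho(t_n))^2\le(r\sigma_n)^q\mF[\rho(t)]\le Cr^{|k|}(r\sigma_n)^2 .
\]
Hence $\int_{B_{r\sigma_n}(x)}\rho(t)\le\int_{B_{2r\sigma_n}(x)}\rho(t_n)+Cr^{|k|}$. By Lemma \ref{lem:smooth}, for each $\eta\in(0,1]$ there is $r_\eta>0$ such that, for all $n$, $x$ and $r\le r_\eta$,
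\begin{equation}\label{eq:static}
\int_{B_{2r}(x)}\rho_n\le\eps:=\tfrac12\min\{\eps(\eta),1\}\quad\Longrightarrow\quad\rho_n\le\eta r^{-N}\ \text{ in }B_{r/2}(x).
\end{equation}
In particular \eqref{eq:H} holds. As there is no profile, Proposition \ref{prop:compact} shows that a subsequence converges to a Dirac mass. This mass is $\delta_0$, because the $\rho_n$ are centred and have second moment one.

\step{Step 2: the mass concentrates at a single scale.} Fix a small $\eta$, to be chosen below. Let $B_{r_n}(a_n)$ be a ball of smallest radius with $\rho_n$-mass $1-\eps$. Then $r_n\to0$ and $a_n\to0$. Translating by $a_n$ preserves \eqref{eq:static} and the property $\mI_{\mu_n}[\rho_n]\to0$, so we assume $a_n=0$. By \eqref{eq:static},
\[
\rho_n(x)\le4^N\eta\,\min\{|x|,r_\eta\}^{-N}\qquad\text{for }|x|\ge2r_n .
\]
Let $m_n(R)=\int_{|x|>R}\rho_n$. For $R=2^jr_n$, with $j\ge1$ fixed, use in \eqref{eq:weak} the field
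\[
\varphi(x)=\min\{(|x|-R)_+,r_\eta\}^{1-k}\frac x{|x|},
\]
which is the gradient of a convex function. It is bounded uniformly in $n$, so the left-hand side of \eqref{eq:weak} tends to zero. Since $\dv\varphi\le(N-k)\min\{|x|,r_\eta\}^{|k|}1_{|x|>R}$, we have $\int\rho_n^m\dv\varphi\le C_1\eta^{m-1}m_n(R)$. The confinement term is non-negative. The integrand of the double integral is non-negative, and
\[
\nabla W(x-y)\cdot(\varphi(x)-\varphi(y))\ge c_1>0\qquad\text{for }|y|\le r_n,\quad 2R\le|x|\le r_\eta .
\]
The constants $c_1$ and $C_1$ depend only on $N$ and $k$. Since $B_{r_n}$ has mass at least $1/2$ and $m_n(r_\eta)\to0$, we obtain
\[
\chi c_1\,m_n(2R)\le C_1\eta^{m-1}m_n(R)+o(1).
\]
Choose $\eta$ with $C_1\eta^{m-1}\le\chi c_1/2$. Then $\limsup_nm_n(2^{j+1}r_n)\le2^{-j}$ for every $j$.

\step{Step 3: conclusion.} By Step 2, the densities $\rho_n'=r_n^N\rho_n(r_n\,\cdot)$ are tight. They still satisfy \eqref{eq:H}, and
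\[
\mI_{r_n^q\mu_n}[\rho_n']=r_n^{2-2k}\,\mI_{\mu_n}[\rho_n]\to0,\qquad r_n^q\mu_n\to0 .
\]
By the minimality of $r_n$, every ball of radius $1/2$ has $\rho_n'$-mass at most $1-\eps$. So no subsequence converges to a Dirac mass. Proposition \ref{prop:compact} now provides a $0$-profile, which is impossible for $\chi>\chi_c$. Therefore $T_*<\infty$, and $\|\rho(t)\|_\infty\to\infty$ by Proposition \ref{prop:exist}.
\end{proof}

\end{document}
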